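\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\v}{\textup{\textsf{v}}}
\newcommand{\e}{\textup{\textsf{e}}}
\renewcommand{\d}{\textup{\textsf{d}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}

\title{Hadwiger's conjecture for highly connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger's conjecture, that graphs with no $K_t$ minor are $(t-1)$-colorable, was disproved in 2026. Its list version was already known to fail by a factor of $2-o(1)$.

We prove that both statements are true for highly connected graphs: there is a constant $C$ such that every $Ct\log\log t$-connected graph with no $K_t$ minor is $(t-1)$-list-colorable.

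We also show that linear connectivity suffices asymptotically: for every $\eps>0$ there is $C$ such that every $Ct$-connected graph with no $K_t$ minor is $(1+\eps)t$-list-colorable. Here both the coefficient $1$ and the linear order of the connectivity are best possible.
\end{abstract}

\section{Introduction}

We consider finite graphs without loops or parallel edges. A graph has a \emph{$K_t$ minor} if it contains $t$ disjoint connected vertex sets, every two of them joined by an edge. Much of the theory of graph minors grew out of the following statement.

\begin{conj}[Hadwiger~\cite{Had43}]\label{c:had}
Graphs with no $K_t$ minor are $(t-1)$-colorable.
\end{conj}

Conjecture~\ref{c:had} was recently disproved by OpenAI~\cite{OAIa}, and a refinement of the construction due to Ryan (see~\cite{PW26}) requires $(3/2-o(1))t$ colors. Recall that a graph is \emph{$k$-list-colorable} if it can be properly colored whenever each vertex must take its color from its own list of at least $k$ colors. For list coloring the conjecture fails already for planar graphs~\cite{Voigt93}, and Steiner~\cite{Ste22} showed that lists of size $(2-o(1))t$ can be necessary.

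In the positive direction, Norin and Postle~\cite{NP20} proved that lists of size $t(\log t)^{1/4+o(1)}$ suffice. After further work, notably by Delcourt and Postle~\cite{DP25}, a linear bound was proved for coloring by Norin and Steiner~\cite{NS26} and for list coloring by OpenAI~\cite{OAIb}. Gu and Xu~\cite{GX26} shortened the latter proof, and Postle and Wood~\cite{PW26} obtained explicit constants.

It remains to understand for which graphs Hadwiger's bound is correct. The counterexamples above have connectivity $O(t)$, whereas a graph with no $K_t$ minor can have connectivity of order $t\sqrt{\log t}$. Highly connected graphs with no $K_t$ minor were studied by B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM09}, and they are central to the argument of~\cite{NP20}, which rests on the following theorem.

\begin{thm}[\cite{NP20}]\label{t:NP}
For $\beta>1/4$, graphs with no $K_t$ minor and connectivity $\Omega(t(\log t)^\beta)$ have $O(t(\log t)^{7/4})$ vertices.
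\end{thm}

Together with~\cite[Proposition 5.1]{PW26}, Theorem~\ref{t:NP} shows that these graphs are $18.63t$-list-colorable for large $t$. We know of no better bound in the literature. Our main result is that they satisfy Hadwiger's conjecture exactly, even for list coloring, and that much lower connectivity is enough.

\begin{thm}\label{t:main}
There exists $C$ such that for every $t\ge 3$, every $Ct\log\log t$-connected graph with no $K_t$ minor is $(t-1)$-list-colorable.
\end{thm}

At linear connectivity we obtain the same conclusion asymptotically.

\begin{thm}\label{t:linear}
For every $\eps>0$ there exists $C$ such that for every $t\ge3$, every $Ct$-connected graph with no $K_t$ minor is $(1+\eps)t$-list-colorable.
\end{thm}

The graphs in both theorems can contain cliques on $(1-o(1))t$ vertices. Moreover, both conclusions fail, even for ordinary coloring, at connectivity $(3-o(1))t$. We do not improve the bounds for graphs of arbitrary connectivity.

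\subsubsection*{Outline of Paper}

The classes of a greedy coloring are pairwise adjacent, so they yield a complete minor if each can be made connected. In Section~\ref{s:knit} we show that connectivity $O(t\log K)$ allows us to connect $t$ sets of size $K$ through a reserved part of a small graph. In Section~\ref{s:small} we check that our graphs are small enough. The results that we quote are collected in Section~\ref{s:prelim}.

Two difficulties remain: a failure of list coloring does not directly provide color classes, and the reserved vertices must also be colored. Our main new tool, in Section~\ref{s:round}, deals with the first. It converts a failure of list coloring into a nearly additive set function which is large on the whole graph and small on every independent set, with no loss in the number of colors. In Section~\ref{s:main} we use this function to choose the reserved vertices and to recover their cost, proving Theorem~\ref{t:main}.

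Sections~\ref{s:linsmall} and~\ref{s:sample} contain the additional tools needed at linear connectivity, and Theorem~\ref{t:linear} is proved in Section~\ref{s:linear}. Examples are given in Section~\ref{s:lower}, and Section~\ref{s:remarks} discusses what is left open.

\subsubsection*{Notation}

We write $\v(G)$ and $\e(G)$ for the numbers of vertices and edges of $G$, and $\d(G)=\e(G)/\v(G)$. Logarithms are natural, and $[n]=\{1,\dots,n\}$. For $X\subseteq V(G)$, the set of all vertices with a neighbor in $X$ is denoted by $N(X)$. We call $X$ \emph{connected} if $G[X]$ is. Two disjoint sets are \emph{adjacent} if an edge joins them. A \emph{$K_t$ model} consists of $t$ disjoint, pairwise adjacent, connected \emph{branch sets}. For a function $w$ on vertices, $w(X)=\sum_{v\in X}w(v)$. A \emph{$p$-random} subset contains each element independently with probability $p$.

\section{Preliminaries and Previous Results}\label{s:prelim}

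We use three results on the density of graphs with no $K_t$ minor.

\begin{thm}[\cite{Kos82}]\label{t:density}
If $t\ge2$ and $\d(G)\ge 3.2t\sqrt{\log t}$, then $G$ has a $K_t$ minor.
\end{thm}

By Theorem~\ref{t:density}, increasing $C$ makes Theorems~\ref{t:main} and~\ref{t:linear} vacuous for any bounded range of $t$. \emph{We therefore assume throughout that $t$ is sufficiently large.} Asymptotic notation refers to $t\to\infty$.

\begin{thm}[\cite{NP20}]\label{t:bip}
There exists $C_{\ref{t:bip}}\ge1$ such that the following holds for $\ell\ge3$. If a bipartite graph with parts $A,B$ has no $K_\ell$ minor, and every vertex of $A$ has degree at least $3\ell$, then $|A|\le C_{\ref{t:bip}}|B|\log \ell$.
\end{thm}

This follows at once from the bound $O(\ell\sqrt{|A||B|\log \ell})+(\ell-2)(|A|+|B|)$ on the number of edges in~\cite[Theorem 3.2]{NP20}.

\begin{thm}[\cite{DP25}]\label{t:DP}
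There exists $C_{\ref{t:DP}}$ such that for every integer $k\ge3$, every graph $G$ with no $K_k$ minor and $\d(G)\ge C_{\ref{t:DP}}k$ has a $k$-connected subgraph on at most $C_{\ref{t:DP}}k\log^4k$ vertices.
\end{thm}

We also use two results on connectivity.

\begin{thm}[\cite{CGGHK17}]\label{t:sample}
There exists $0<\gamma\le1/2$ such that if $G$ is $k$-connected and $\gamma kp^2\ge\log\v(G)$, then a $p$-random subset of $V(G)$ induces a $\gamma kp^2$-connected graph with probability at least $1-e^{-\gamma kp^2}$.
\end{thm}

\begin{thm}[\cite{HO96}, see also~\cite{CK14}]\label{t:HO}
Let $T$ be an independent set in a graph $G$, and suppose that no two vertices of $T$ can be separated by deleting fewer than $k$ vertices outside $T$. Then every edge with no end in $T$ can be either deleted or contracted so as to preserve this property.
\end{thm}

\section{Connecting large sets}\label{s:knit}

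Linkage theorems such as that of Bollob\'as and Thomason~\cite{BT96} connect $\ell$ sets of size $K$ when the connectivity is of order $\ell K$. In small graphs, order $\ell\log K$ suffices. The proof combines the greedy Steiner tree argument of Klein and Ravi~\cite{KR95} with an exponential potential. A family of tests certifying connectivity is also used in~\cite{OAIb,PW26}.

\begin{lem}\label{l:knit}
Let $k$ be sufficiently large, $2\le K\le k^2$ and $k\ge10^4\ell\log K$. Let $H$ be a $k$-connected graph on $n\le k^{1.1}$ vertices. For $i\in[\ell]$ let $\mc N_i$ be a non-empty family of at most $K$ subsets of $V(H)$, each of size at least $k$. Then there are disjoint connected sets $T_1,\dots,T_\ell$ such that $T_i$ meets every member of $\mc N_i$.
\end{lem}

\begin{proof}
We define a family of vertex sets called \emph{tests}. The members of each $\mc N_i$ and the neighborhoods of vertices are tests. Let $m=\lceil 2(n/k)\log n\rceil$. For non-empty $X,Y\subseteq V(H)$ of size at most $m$, put $O=V(H)\setminus(N(X)\cup N(Y))$. If $|O|\ge k/2$, then $O$ is a test. Otherwise Menger's theorem gives $\lceil k/2\rceil$ disjoint paths from $N(X)$ to $N(Y)$ in $H\setminus O$. We may take each to have at most two vertices, and their union is a test. There are at most $\exp(k^{0.2})$ tests, each of size at least $k/2$. Call a set $D$ \emph{thin} if it contains at most a tenth of every test.

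\medskip\noindent\emph{Claim 1. If $D$ is thin, then $H\setminus D$ is $k/10$-connected.}

Suppose that $|Z|<k/10$ and that $V(H)\setminus(D\cup Z)$ is partitioned into non-empty, non-adjacent sets $A$ and $B$. Every vertex of $A$ has at least $0.8k$ neighbors in $A$. Choosing $m$ random vertices of $A$, we find $X\subseteq A$ with $A\subseteq N(X)$. Choose $Y\subseteq B$ in the same way. Then $O\subseteq D\cup Z$, so $|O|<k/2$ as $D$ is thin. Each of the $\lceil k/2\rceil$ paths chosen for $X,Y$ meets $D\cup Z$. But $D$ meets at most a fifth of them, and $|Z|<k/10$. This contradiction proves the claim.

\medskip\noindent\emph{Claim 2. Let $D$ be thin, $i\in[\ell]$, and let $y$ be a positive function on $V(H)$ with sum $1$. Then $H\setminus D$ has a connected set $T$ meeting all members of $\mc N_i$, with $y(T)\le 70(\log K)/k$.}

Regard $y$ as a cost, and start with $T=\emptyset$. If $c$ members of $\mc N_i$ are disjoint from $T$, then by averaging some vertex outside $D$ lies in $j\ge1$ of them and costs at most $2j/(kc)$. Adding such vertices, we meet all members with at most $K$ vertices, at cost at most $2(1+\log K)/k$.

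Now suppose that $T$ has $c\ge2$ components, and let $\rho=20/(kc)$. We reduce the number of components at a cost of at most $3\rho$ per component lost. In total this costs at most $60(\log K)/k$, which proves the claim.

Give the vertices of $T$ cost zero. For a component $X$, let $d_X(v)$ be the least cost of a path from $X$ to $v$ in $H\setminus D$, not counting $v$. We may assume that no path of cost less than $\rho$ joins two components. Then for $0<r<\rho$ the set
$$\{v: d_X(v)<r\le d_X(v)+y(v)\}$$
separates $X$ from the other components, and so has size at least $k/10$. Let $\lambda_X(v)\le\min\{\rho,y(v)\}$ be the measure of the set of $r$ for which it contains $v$. Then $\sum_{X,v}\lambda_X(v)\ge c\rho k/10=2$, so some $v\notin T$ has $\sum_X\lambda_X(v)\ge2y(v)$. If $j$ terms of this sum are positive, then $j\ge2$ and $j\rho\ge2y(v)$. Joining $v$ to these $j$ components costs at most $y(v)+j\rho\le3(j-1)\rho$, as required.

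\medskip
We now choose $T_1,\dots,T_\ell$ in turn. Let $D$ be the union of the sets already chosen, and suppose that it is thin. For a test $Q$ let $a_Q=\exp(\sqrt k\,|D\cap Q|/|Q|)$, and let $\Phi=\sum_Qa_Q$. The function $y_0(v)=\Phi^{-1}\sum_{Q\ni v}a_Q/|Q|$ has sum $1$. Claim 2 with $y=(y_0+1/n)/2$ gives the next set $T$, with $y_0(T)\le b$ and $|T|\le bn$, where $b=140(\log K)/k$. Each exponent increases by at most $1$, and $e^x\le1+2x$ on $[0,1]$. Hence $\Phi$ grows by a factor of at most $1+2b\sqrt k$. After at most $\ell$ steps every test satisfies $|D\cap Q|/|Q|\le k^{-0.3}+2b\ell\le1/10$, so $D$ remains thin.
\end{proof}

A \emph{$k$-reservoir} in $G$ is a set $R$ of at most $k^{1.1}$ vertices such that $G[R]$ is $k$-connected. A non-empty set $X\subseteq V(G)\setminus R$ is \emph{anchored} if every component of $G[X]$ has at least $k$ neighbors in $R$.

\begin{cor}\label{c:knit}
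Let $k$ be sufficiently large, let $2\le K\le k$ be an integer with $k\ge10^4\ell\log(2K)$, and let $G$ have a $k$-reservoir. Suppose that $G$ contains either
\begin{itemize}
\item[(i)] $\ell$ disjoint anchored sets $X_1,\dots,X_\ell$, each having at most $K$ components and non-adjacent to at most $K$ of the earlier sets, or
\item[(ii)] $K^2$ disjoint models of $K_{2\lceil \ell/K\rceil}$ whose branch sets are anchored.
\end{itemize}
Then $G$ has a $K_\ell$ model in which every branch set contains one of the given sets.
\end{cor}

\begin{proof}
For (i), let $\mc N_i$ consist of the neighborhoods in the reservoir of the components of $X_i$ and of the earlier sets non-adjacent to $X_i$. With $T_i$ from Lemma~\ref{l:knit}, the sets $X_i\cup T_i$ form a model.

For (ii) we argue as in~\cite{NPS23}. Divide $[\ell]$ into $K$ groups of size at most $\lceil\ell/K\rceil$. Assign a separate model to each pair of groups, and give each member of the two groups one of its branch sets. Let $X_i$ be the union of the sets given to $i$. These unions are pairwise adjacent, so (i) applies.
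\end{proof}

\section{Bounding the number of vertices}\label{s:small}

To apply Lemma~\ref{l:knit} we need a version of Theorem~\ref{t:NP} at lower connectivity. We begin as in~\cite{NP20}. A \emph{$(k,M)$-system} in $G$ is a family of $M$ disjoint $k$-connected subgraphs, called \emph{hubs}, with at most $t\log^5t$ vertices each, such that after deleting any set of fewer than $k$ vertices of $G$, all remaining hub vertices lie in one component.

\begin{lem}\label{l:hubs}
Let $k$ be an integer with $t\le k\le t\sqrt{\log t}$. If $G$ is $(4C_{\ref{t:DP}}+3)k$-connected and has no $K_t$ minor and no $(k,M)$-system, then $\v(G)\le Mt\log^7t$.
\end{lem}

\begin{proof}
Take a maximal family of disjoint $k$-connected subgraphs with at most $t\log^5t$ vertices each, and let $X$ be the union of their vertex sets. There are fewer than $M$ of them, so $|X|\le Mt\log^5t$. By Theorem~\ref{t:DP}, at least half of the vertices of $G\setminus X$ have degree at most $4C_{\ref{t:DP}}k$ in $G\setminus X$. Each of these has at least $3t$ neighbors in $X$. Theorem~\ref{t:bip} gives $\v(G\setminus X)\le2C_{\ref{t:bip}}|X|\log t$.
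\end{proof}

\begin{lem}\label{l:nodes}
Let $G$ have a $(k,M)$-system with $k\ge t/\log^2t$ and $M\le t^{0.01}$, and let $k'=\gamma k/4$. Then there are disjoint connected sets, called \emph{nodes} and colored red and blue, which cover all hub vertices, such that each node meets some hub and has at most one vertex in each hub, and
\begin{itemize}
\item[(i)] in each hub, the red vertices and the blue vertices both induce $k'$-connected graphs, and each red vertex has at least $k'$ blue neighbors;
\item[(ii)] contracting the blue nodes turns them into a $k'$-reservoir;
\item[(iii)] whenever the hubs are split into two non-empty families, at least $k'$ red nodes meet both.
\end{itemize}
\end{lem}

\begin{proof}
For each hub add a new vertex adjacent to all of its vertices. The set $T$ of new vertices satisfies the hypothesis of Theorem~\ref{t:HO}. Eliminate the edges with no end in $T$ one at a time. If the ends have a common neighbor in $T$, delete the edge, which clearly preserves the hypothesis. Otherwise apply Theorem~\ref{t:HO}. The vertices finally adjacent to $T$ correspond to the required nodes, and for every split of the hubs at least $k$ nodes meet both families.

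Let $G^*$ be the graph on the nodes in which two nodes are adjacent if an edge of a hub joins them. It is $k$-connected and has at most $Mt\log^5t\le (k')^{1.1}$ vertices. Color the nodes independently and uniformly. By Theorem~\ref{t:sample} and the Chernoff bound, with positive probability (i) holds and both color classes induce $k'$-connected subgraphs of $G^*$. This gives (ii). If (iii) failed, the red nodes meeting both families would form a cutset of size less than $k'$ in the red subgraph.
\end{proof}

By (i), a connected subset of the union of the red nodes is anchored to the reservoir in (ii) as soon as it meets a hub.

\begin{lem}\label{l:small}
There exists $C$ such that every $Ct\log\log t$-connected graph with no $K_t$ minor has at most $t\log^9t$ vertices.
\end{lem}

\begin{proof}
Let $q=\lceil\sqrt{\log t}\rceil$ and $k=\lceil 10^5\gamma^{-1}t\log\log t\rceil$. By Lemma~\ref{l:hubs} it suffices to exclude a $(k,q^2)$-system. Given one, apply Lemma~\ref{l:nodes}. By Theorem~\ref{t:density} the red part of each hub has a $K_{2\lceil t/q\rceil}$ model. Corollary~\ref{c:knit}(ii) gives a $K_t$ minor.
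\end{proof}

\section{List coloring vs.\ obstructions}\label{s:round}

A graph has large fractional chromatic number exactly when some weighting gives the whole graph large weight and each independent set weight at most $1$. We show that a failure of list coloring has a similar certificate, in which the weighting is only approximately additive. This plays the role of the rounding lemma of Norin and Steiner~\cite{NS26}, but it handles lists and needs no bound on the independence number.

Every function $\Psi$ on the subsets of a set $W$ has a unique expansion $\Psi(J)=\sum_{S\subseteq J}\Psi_S$. For $B\ge1$ and $I\subseteq W$ define
$$\|\Psi\|_B=\Big(\sum_{S\ne\emptyset}B^{-|S|}\Psi_S^2\Big)^{1/2},\qquad \Psi^I(J)=\Psi(I\cup J)-\Psi(J)\quad(J\subseteq W\setminus I).$$
Note that $(\Psi^{\{v\}})_S=\Psi_{S\cup\{v\}}$.

A \emph{$B$-obstruction} in $G$ is a pair $(W,\Psi)$, where $W\subseteq V(G)$ and $\Psi$ is a non-decreasing function on the subsets of $W$ with $\Psi(\emptyset)=0$ and $w(v):=\Psi(\{v\})>0$ for all $v\in W$, such that
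\begin{itemize}
\item $\Psi(I)\le1$ for every independent $I\subseteq W$, and
\item $\|\Psi^I\|_B\le Bw(I)$ for every $I\subseteq W$.
\end{itemize}
Its \emph{weight} is $w(W)$. Every vertex has weight at most $1$, and the restriction of a $B$-obstruction to a subset of $W$ is a $B$-obstruction.

\begin{thm}\label{t:round}
Let $G$ be a graph on $n$ vertices, let $B\ge4$, and let $k$ be a positive integer with $k^2\ge2B^3n$. Suppose that every $B$-obstruction in $G$ has weight at most $k$. Then for every assignment of lists of size $k$ and every $\omega:V(G)\to[0,\infty)$, there is a proper coloring from the lists of all vertices outside some set $U$ with $\omega(U)\le4\omega(V(G))/B$.
\end{thm}

\begin{proof}
Write $V=V(G)$. Let the colors be $1,\dots,m$, and let $V_j$ be the set of vertices whose list contains $j$. For $U\subseteq V$, let $F_j(U)$ be the least $\omega$-weight left uncolored by a proper partial coloring of $G[U]$ from the lists using only colors in $[j]$. Adding $v$ to $U$ increases $F_j(U)$ by between $0$ and $\omega(v)$.

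Let $x=(1-2/B)/k$, and let $p_j(v)=1/B+x\,|\{i\le j:v\in V_i\}|$. Let $U_j$ contain each $v$ independently with probability $p_j(v)$. Then $\E F_0(U_0)=\omega(V)/B$ and $F_m(V)\le\E F_m(U_m)+\omega(V)/B$. Since $\sum_j\omega(V_j)=k\omega(V)$, it suffices to prove that
\begin{equation}\label{e:step}
\E F_j(U_j)-\E F_{j-1}(U_{j-1})\le 2x\,\omega(V_j)/B.
\end{equation}

Let $U$ contain each $v$ independently with probability $p(v)$, equal to $p_{j-1}(v)/(1-x)$ on $V_j$ and to $p_{j-1}(v)$ elsewhere. Let $Y$ be an independent $x$-random subset of $V_j$. Then $U\setminus Y$ is distributed as $U_{j-1}$, and $U\cup Y$ as $U_j$. In particular $1/B\le p(v)\le1-1/B$. For $J\subseteq V_j$ put
$$\Phi(J)=\E\big[F_j(U\cup J)-F_{j-1}(U\setminus J)\big].$$
The left side of \eqref{e:step} is $\E\Phi(Y)=\sum_Sx^{|S|}\Phi_S$. The function $\Phi$ is non-decreasing. Also $\Phi(I)\le0$ for independent $I$, because all of $I$ can receive color $j$.

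We claim that
\begin{equation}\label{e:norm}
\|\Phi^I\|_B\le\omega(I)\qquad\text{for all }I\subseteq V_j.
\end{equation}
Expand a function $f(U)$ as $\sum_S\hat f(S)\prod_{v\in S}\chi_v$ in the orthonormal basis given by $\chi_v=(\mathbf 1_{v\in U}-p(v))/\sqrt{p(v)(1-p(v))}$. Fixing the coordinates in $J$ and averaging over the others leaves only the terms with $S\subseteq J$. As $|\chi_v|\le\sqrt B$, the functions $J\mapsto\E f(U\cup J)$ and $J\mapsto\E f(U\setminus J)$ have coefficient at $S$ of absolute value at most $B^{|S|/2}|\hat f(S)|$. So their norms $\|\cdot\|_B$ are at most the standard deviation of $f(U)$. Now $\Phi^I(J)=\E f(U\cup J)+\E g(U\setminus J)$, where
$$f(U)=F_j(U\cup I)-F_j(U),\qquad g(U)=F_{j-1}(U)-F_{j-1}(U\setminus I).$$
Both take values in $[0,\omega(I)]$, and \eqref{e:norm} follows.

By \eqref{e:norm} for single vertices and the Cauchy--Schwarz inequality,
$$\sum_{|S|\ge2}x^{|S|}|\Phi_S|\le\sum_{v\in V_j}x\,\omega(v)\sqrt{(1+Bx^2)^n-1}\le x\,\omega(V_j)/B.$$
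Let $W=\{v\in V_j:\Phi_{\{v\}}>\omega(v)/B\}$. The linear terms outside $W$ contribute at most $x\,\omega(V_j)/B$. It remains to show that $\Phi(\emptyset)+x\sum_{v\in W}\Phi_{\{v\}}\le0$.

This is clear if $W=\emptyset$. Otherwise $\Phi(\emptyset)<0$, since $\Phi(\{v\})\le0$ for $v\in W$. Let $\Psi=(\Phi-\Phi(\emptyset))/|\Phi(\emptyset)|$ on the subsets of $W$. By \eqref{e:norm} and the definition of $W$, the pair $(W,\Psi)$ is a $B$-obstruction. Hence $\sum_{v\in W}\Phi_{\{v\}}\le k|\Phi(\emptyset)|$, and $xk\le1$ finishes the proof.
\end{proof}

For a $B$-obstruction $(W,\Psi)$, a set $I\subseteq W$ and $\xi>0$, let
$$E_\xi(I)=\{v\in W\setminus I:\ \Psi(I\cup\{v\})<\Psi(I)+(1-\xi)w(v)\}.$$
The coefficient of $\Psi^I$ at $\{v\}$ is $\Psi(I\cup\{v\})-\Psi(I)-w(v)$. Therefore
\begin{equation}\label{e:bad}
\sum_{v\in E_\xi(I)}w(v)^2\le B^3w(I)^2/\xi^2.
\end{equation}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

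Let $G$ be a $\kappa$-connected graph with no $K_t$ minor, where $\kappa=Ct\log\log t$ and $C$ is a large absolute constant. By Lemma~\ref{l:small}, $n=\v(G)\le t\log^9t$. Set
$$u=\lceil t/\log^{12}t\rceil,\qquad B=\lceil\log^{22}t\rceil,\qquad\text{so that}\quad n/B\le u/40.$$

The last step of the next proof uses the fact that two disjoint independent sets are adjacent if their union is too large to be independent. Its unweighted form is familiar from refinements of the Duchet--Meyniel theorem~\cite{KPT05,BLW11}.

\begin{lem}\label{l:exact}
Every $B$-obstruction in $G$ has weight at most $t-u/2$.
\end{lem}

\begin{proof}
Suppose not. After deleting vertices, we obtain a $B$-obstruction $(W,\Psi)$ in which every vertex has weight at least $1/B$ and
$$t-u/2-u/40\le w(W)\le t.$$
Write $E(I)=E_{1/B}(I)$. By \eqref{e:bad}, $|E(I)|\le B^9$ whenever $w(I)\le B$. Let $\eps=10^{-3}$ and $K=B^{10}$.

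\medskip\noindent\emph{Step 1: the reservoir.}
Let $A$ consist initially of the at most $t/\eps$ vertices of weight more than $\eps$, and write $Y=W\setminus A$ and $y=w(Y)$. While $y>u/4$ and some set of at most $100t$ vertices of $Y$ has weight at least $\eps y$, move that set to $A$. This happens $O(\log\log t)$ times, so at the end $|A|\le\kappa/2$.

Let $k=\gamma\eps^2\kappa/16$, and take an $\eps/2$-random subset $R_0$ of $V(G)\setminus A$. By Theorem~\ref{t:sample} and the Chernoff and Markov inequalities, we can choose it so that $G[R_0]$ is $2k$-connected, every vertex of $G$ has at least $2k$ neighbors in $R_0$, and $w(R_0\cap Y)\le\eps y$.

Choose successively $u$ disjoint subsets of $R_0$, of size at most $\log^{11}t$, each containing a neighbor of every vertex of $G$. Random choices work, because together they use at most $t$ vertices, and so every vertex retains at least $t$ unused neighbors in $R_0$. The rest of $R_0$ is a $k$-reservoir, and every non-empty set outside it is anchored. The $u$ chosen sets are adjacent to all non-empty sets disjoint from them. As $k\ge10^4t\log(2K)$, Corollary~\ref{c:knit}(i) gives the following.

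\begin{itemize}
\item[$(\star)$] There is no sequence of $t-u$ disjoint non-empty subsets of $W\setminus R_0$, each of size at most $K$ and non-adjacent to at most $K$ of the earlier ones.
\end{itemize}

\noindent\emph{Step 2: the vertices of $A$.}
We distribute vertices of $A$ among independent sets $H_1,\dots,H_m$, starting with $m=0$. We maintain that $\Psi(H_i)\ge(1-1/B)w(H_i)$, and that each set is non-adjacent to at most $K$ earlier ones. Thus $w(H_i)\le2$ and $|H_i|\le2B$, and $m<t-u$ by $(\star)$.

While at least $u/10$ vertices of $A$ are unassigned, one of them, say $v$, lies in at most $10tB^9/u\le K$ of the sets $E(H_i)$. If there is an $i$ such that $v\notin E(H_i)$ and $v$ has no neighbor in $H_i$, add $v$ to $H_i$. Otherwise start a new set $\{v\}$.

At the end let $h_i=\Psi(H_i)\le1$. Then
\begin{equation}\label{e:total}
\sum_ih_i+y\ge w(W)-u/10-t/B\ge t-u+u/3.
\end{equation}
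Since $m<t-u$, we have $y>u/3$. By the choice of $A$, every set of at most $100t$ vertices of $Y$ therefore has weight less than $\eps y$. In particular $|Y\setminus R_0|>100t$.

\medskip\noindent\emph{Step 3: the vertices of $Y$.}
We choose a random sequence of distinct vertices of $Y\setminus R_0$, in rounds. A round first builds an independent set, called a \emph{piece}. While the piece has fewer than $2B$ vertices and at least $t^{0.9}$ unchosen vertices have no neighbor in it, add one of these uniformly at random. The round ends with a \emph{batch} of $30$ successive uniformly random unchosen vertices. We start a new round as long as fewer than $t$ rounds have been made and at least $100t$ vertices are unchosen. Finally, we choose one more batch for each $H_i$. At least $t$ vertices are unchosen at all times.

Fix $H\in\{\emptyset,H_1,\dots,H_m\}$ and a union of at most four intervals of positions in the sequence, each of length at most $2B$. Let $J$ be the set of vertices in these positions. Given the past, a vertex of $J$ belongs to $E(H\cup J')$, where $J'$ is the earlier part of $J$, with probability at most $B^9t^{-0.9}$. This happens six or more times with probability at most $t^{-5.4+o(1)}$, while $H$ and the intervals can be chosen in at most $t^{5+o(1)}$ ways. As $\Psi$ is non-decreasing, with high probability all these choices satisfy $\Psi(H\cup J)\ge\Psi(H)+(1-1/B)w(J)-5\eps$. Consequently
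\begin{equation}\label{e:add}
\Psi(H)+w(J)\le1+6\eps\qquad\text{whenever $H\cup J$ is independent.}
\end{equation}

If a piece ends with fewer than $2B$ vertices, then a given later batch is non-adjacent to it with probability at most $(t^{-0.1})^{30}$. So we can fix an outcome in which this never happens and \eqref{e:add} holds. By \eqref{e:add}, every piece has weight at most $1+6\eps$, and thus has fewer than $2B$ vertices.

Let $P_1,\dots,P_N$ be the pieces. Applying $(\star)$ to the sets $H_i$ and $P_j$, each together with its batch, gives $m+N<t-u$. Hence the rounds stopped with fewer than $100t$ vertices unchosen. Discounting these, the batches of the rounds, and $R_0$, we find $\sum_jw(P_j)\ge(1-3\eps)y$. On the other hand, \eqref{e:total} gives $N+\sum_i(1-h_i)\le y$. It follows that
$$N\ge(1-9\eps)y,\qquad\sum_i(1-h_i)\le9\eps y,\qquad\sum_j\big(1+6\eps-w(P_j)\big)\le9\eps y.$$
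Thus at least $0.8y$ pieces have weight at least $0.95$, and at least $m-0.1y$ of the sets $H_i$ have $h_i\ge0.6$. We keep only these pieces and sets, and discard the batches.

\medskip\noindent\emph{Step 4: splitting the pieces.}
Split each piece into two intervals of weight at least $0.47$, called \emph{halves}. While some unused half is non-adjacent to four other unused halves, split it into four intervals of weight at least $0.11$, add one to each of the four others, and declare all five used. Every enlarged half is independent and has weight at least $0.58$. The enlarged and unused halves together number at least $\frac45\cdot1.6y>1.2y$.

By \eqref{e:add}, each of them is adjacent to every remaining $H_i$, since $0.6+0.47>1+6\eps$. Likewise each enlarged half is adjacent to every other enlarged or unused half, since $0.58+0.47>1+6\eps$. An unused half is non-adjacent to at most three other unused halves. We have found at least $m+y\ge t-u$ sets contradicting $(\star)$.
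\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider lists of size $t-1$, and reserve each color independently with probability $u/(4t)$. By the Chernoff bound, we may assume that every list has between $u/5$ and $u/3$ reserved colors, and hence at least $\lceil t-u/2\rceil$ others. By Lemma~\ref{l:exact} and Theorem~\ref{t:round} with $\omega=1$, the unreserved colors can be used to color all but $4n/B\le u/10$ vertices. Give the remaining vertices distinct reserved colors from their lists.
\end{proof}

\section{The number of vertices at linear connectivity}\label{s:linsmall}

We turn to Theorem~\ref{t:linear}, for which we need a substitute for Lemma~\ref{l:small}. We first prove a separator lemma, using ball growing in the manner of Plotkin, Rao and Smith~\cite{PRS94}.

\begin{lem}\label{l:sep}
Let $\Lambda\ge50$ be an integer with $\Lambda^7\le t$ and $\Lambda^{27}t\le n\le e^\Lambda$. Let $G$ have no $K_t$ minor, at most $n$ vertices, and maximum degree at most $\Lambda t$. Then deleting some set of at most $n/\Lambda$ vertices leaves components with at most $nt/\Lambda$ edges each.
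\end{lem}

\begin{proof}
Suppose not. We construct $h=\lfloor n/(4\Lambda^{13})\rfloor$ disjoint connected sets of size at most $2\Lambda^{12}$, one at a time.

Delete the sets constructed so far, which have at most $n/(2\Lambda)$ vertices in total. In what remains, grow a ball until its next layer is at most $1/(2\Lambda)$ times its size. Delete that layer, put the ball aside, and repeat. Every ball has radius at most $\Lambda^3$, and at most $n/\Lambda$ vertices are deleted altogether. So some ball has more than $nt/\Lambda$ edges. Repeatedly removing its vertices of degree less than $t/(2\Lambda)$ leaves a subgraph $H$ with minimum degree at least $t/(2\Lambda)$ and at least $nt/(2\Lambda)$ edges. Thus $\v(H)\ge n/\Lambda^2$. We will choose at most $\Lambda^9$ vertices of $H$, and form the next set by joining them to the center of the ball by shortest paths.

A vertex \emph{sees} a set if it has a neighbor in it, and is \emph{busy} if it sees at least $b=t/\Lambda^7$ of the earlier sets.

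Suppose first that $H$ has at least $n/\Lambda^5$ busy vertices. Any family of fewer than $\Lambda t$ earlier sets is seen at most $2\Lambda^{14}t^2\le(n/\Lambda^5)b/2$ times in total. So some busy vertex of $H$ sees at least $b/2$ sets outside the family. Choosing vertices greedily, we make the new set adjacent to at least $\Lambda t$ earlier sets.

Suppose next that $H$ has fewer than $n/\Lambda^5$ busy vertices. Let $Y$ consist of these and of the neighbors of the vertices chosen so far in this step. Then $|Y|\le2n/\Lambda^5$, so some vertex of $H$ has at most $t/(4\Lambda)$ neighbors in $Y$, and hence at least $t/(4\Lambda)$ neighbors in $H\setminus Y$. Choosing $\Lambda^9$ vertices in this way, we make at least $\Lambda^8t/4$ non-busy vertices see the new set. A vertex is counted here at most $2b$ times in the whole construction, so this case occurs at most $8n/\Lambda^{15}\le h/2$ times.

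Contracting the $h$ sets gives a minor of density at least $\Lambda t/2\ge3.2t\sqrt{\log t}$, contrary to Theorem~\ref{t:density}.
\end{proof}

\begin{lem}\label{l:linsmall}
There exists $C$ such that every $Ct$-connected graph with no $K_t$ minor has at most $t^{1+o(1)}$ vertices.
\end{lem}

\begin{proof}
Fix an integer $q\ge\max\{1080^4,(640/\gamma)^2\}$, and an integer $C_1$ large in terms of $q$ and $\gamma$. Let $J=\lceil\log\log t/\log q\rceil$, and define
\begin{gather*}
\ell_0=t,\quad\ell_{j+1}=2\lceil\ell_j/q\rceil,\qquad k_0=C_1t,\quad k_{j+1}=\lfloor\gamma k_j/80\rfloor,\\
M_J=\lceil\log^{10}t\rceil,\quad M_j=M_{j+1}^{1080}.
\end{gather*}
For $j\le J$ we have $\ell_j\ge t/\log^2t$ and $k_j\ge C_1q^{j/2}\ell_j$. Also $\log M_0=O((\log t)^{1/4}\log\log t)$.

We prove by downward induction on $j$ that a graph with no $K_t$ minor and with a $(k_j,M_j)$-system has a $K_{\ell_j}$ model in which every branch set meets a hub. The case $j=0$ and Lemma~\ref{l:hubs} then give the lemma. For $j=J$, apply Theorem~\ref{t:density} to one hub.

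Let $j<J$, write $\ell=\ell_j$, $M=M_j$, $N=M_{j+1}$ and $\kappa=k_{j+1}\ge3\ell$, and suppose that there is no such model. Apply Lemma~\ref{l:nodes}, noting that $k'\ge20\kappa$. For a set $S$ of red nodes, call a family $\mc X$ of at most $N$ hubs \emph{$S$-rich} if
\begin{itemize}
\item[(a)] at least $3\ell$ nodes of $S$ meet hubs of $\mc X$, and
\item[(b)] whenever $\mc X$ is split into two non-empty families, at least $\kappa/N$ red nodes outside $S$ meet both and meet no hub outside $\mc X$.
\end{itemize}

\noindent\emph{Claim. There are at most $N^4|S|/t$ pairwise disjoint $S$-rich families.}

By Lemma~\ref{l:knit}, the blue part of each hub contains at least $t/N$ disjoint connected sets, each adjacent to all red vertices of the hub. By (b), for an $S$-rich family we can greedily choose at least $\kappa/N^2\ge t/N^3$ disjoint collections of fewer than $N$ nodes as in (b), each collection connecting all hubs of the family. Add to each collection one blue set from every hub of the family. This gives at least $t/N^3$ disjoint connected sets, each adjacent to at least $3\ell$ nodes of $S$. Sets obtained from disjoint families are disjoint. Contracting these sets and the nodes of $S$, we obtain the claim from Theorem~\ref{t:bip}.

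\medskip
Let $\Gamma$ be the graph on the red nodes in which two nodes are adjacent if an edge of a hub joins them, and let $\Lambda=N^{20}$. At most $MNt/\Lambda$ nodes meet more than $\Lambda$ hubs. Delete them, and apply Lemma~\ref{l:sep} to the rest of $\Gamma$, with $n=MNt$ and with $\Lambda^2$ in place of $\Lambda$. Let $S$ be the set of all deleted nodes. Then $|S|\le2MNt/\Lambda$, and each component of $\Gamma\setminus S$ has at most $MNt^2/\Lambda^2$ edges.

Call a hub \emph{bad} if it meets at least $3\ell$ nodes of $S$, and \emph{good} otherwise. By the claim there are at most $2M/N^{15}\le M/4$ bad hubs. Let $S'$ consist of $S$ and all red nodes meeting bad hubs, so that $|S'|\le3Mt/N^{14}$. The \emph{core} of a good hub is its red part with the vertices in nodes of $S$ removed. It is $\kappa$-connected, so it has at least $\kappa^2/2$ edges and lies in one component of $\Gamma\setminus S$. An edge of $\Gamma\setminus S$ comes from at most $\Lambda$ hubs. Hence a component contains at most $2MN(t/\kappa)^2/\Lambda\le M/(4q^2)$ cores.

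Partition the good hubs as follows. Start with one part, and repeatedly split a part in two if fewer than $\kappa$ red nodes outside $S$ meet both sides. Let $P$ be the final number of parts. Call a red node outside $S$ \emph{shared} if it meets at least two parts. Each split increases the number of incidences between parts and shared nodes by at most $2\kappa$, so there are at most $2\kappa P$ such incidences.

Call a part \emph{large} if it has at least $N$ hubs. The red nodes outside $S$ that meet a large part lie in one component of $\Gamma\setminus S$, and in their union any $N$ of its cores form a $(\kappa,N)$-system. If the large parts contain at least $M/4$ hubs, then $q^2$ different components contain such a system. The induction hypothesis and Corollary~\ref{c:knit}(ii) then give the required model.

So the large parts contain fewer than $M/4$ hubs, and the other parts contain at least $M/2$. The other parts therefore number at least $M/(2N)$ and at least $2P/3$. At most $P/3$ parts meet more than $6\kappa$ shared nodes. Thus at least $M/(6N)$ parts $\mc X_0$ are not large and meet at most $6\kappa$ shared nodes.

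Given such a part, start with $\mc X=\mc X_0$. While some split of $\mc X$ violates (b) for $S'$, replace $\mc X$ by one side. At the end, Lemma~\ref{l:nodes}(iii) gives at least $20\kappa$ red nodes meeting both a hub in $\mc X$ and a hub outside it. One that is neither shared nor in $S'$ meets only hubs of $\mc X_0$, and so was counted in the first split that separated two of its hubs. There are at most $\kappa$ of these. Hence at least $13\kappa\ge3\ell$ belong to $S'$, and $\mc X$ is $S'$-rich. The claim gives $M/(6N)\le3M/N^{10}$, a contradiction.
\end{proof}

\section{Independent sets in sparse random subsets}\label{s:sample}

Obstructions are almost additive inside a sparse random set. We show that such a set contains a heavy independent set, adapting the decomposition used by Reed and Seymour~\cite{RS98} for fractional coloring.

\begin{lem}\label{l:RS}
Let $s\le t$ and $0<a\le2$. Let $G$ have no $K_s$ minor and at most $t^2$ vertices, and let $w:V(G)\to[t^{-0.01},1]$ satisfy $w(V(G))\ge104sa+t^{0.99}$. Then with probability more than $1/2$, a $t^{-0.9}$-random subset $Z$ of $V(G)$ contains an independent set of weight at least $a$.
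\end{lem}

\begin{proof}
Suppose not. Let $r=\lceil2t^{0.01}\rceil$, so that any $r$ vertices have weight at least $a$. View $Z$ as a union of $r$ independent \emph{layers}, each $p$-random with $p\ge t^{-0.92}$. A layer misses a given set of size at least $t^{0.93}$ with probability at most $\exp(-t^{0.01})$. Let $\bar w$ be $w$ rounded up to a power of two. Its level sets, of which there are at most $\log t$, are called \emph{classes}.

No set of at least $t^{0.97}$ vertices induces a $t^{0.95}$-degenerate graph. Otherwise half of its vertices have degree at most $4t^{0.95}$ in it, and with high probability we can greedily pick one of these from each layer to form an independent set.

Take independent copies $Z_1,\dots,Z_s$ of $Z$, each conditioned on containing no independent set of weight at least $a$. We maintain a set $U$, initially $V(G)$, and disjoint connected sets outside $U$, called \emph{eggs}, with labels in $[s]$. For each $i$ we also maintain an independent set $I_i\subseteq Z_i$ contained in the union of the eggs labeled $i$. We require the following.
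\begin{itemize}
\item The eggs adjacent to any one component of $G[U]$ are pairwise adjacent and have distinct labels.
\item The total $\bar w$-weight of the eggs is at most $52\sum_i\bar w(I_i)$.
\end{itemize}
Whenever a vertex of $U$ has fewer than $t^{0.95}$ neighbors of its own class in $U$, discard it. By the previous paragraph, fewer than $t^{0.99}$ vertices are ever discarded. If there is no such vertex, take a component $D$ of $G[U]$, and let $A$ be the set of its vertices with maximum $\bar w$. Then $|A|\ge t^{0.95}$.

\medskip\noindent\emph{Case 1: some egg $X$ adjacent to $D$ has $|A\setminus N(X)|\ge t^{0.93}$.}
Let $i$ be its label, and expose the next layer $Z'$ of $Z_i$. We need $Z'$ to contain a vertex $z_0\in A\setminus N(X)$ and, for each $x\in D$, a neighbor $z(x)\in D$ in the class of $x$. Choose a maximal independent subset $J$ of $(Z'\cap D)\setminus N(X)$ greedily, in order of non-increasing $\bar w$, starting with $z_0$.

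Assign to each $x\in D$ an \emph{owner}. The owner of $z_0$ is $z_0$. For other $x$, the owner is $X$ if $x$ or $z(x)$ is in $N(X)$. Otherwise it is a vertex $v\in J$, equal or adjacent to $z(x)$, with $\bar w(v)\ge\bar w(x)$. Thus $x$ is connected to its owner by at most two vertices of its class, counting $x$ itself.

Join two owners if they own adjacent vertices. Since $D$ is connected, this graph has a path $X,v_1,\dots,v_m=z_0$. Realize each of its edges using at most four vertices. Move these vertices and $v_1,\dots,v_m$ from $U$ to $X$, and add $v_1,\dots,v_m$ to $I_i$. The weight added to $X$ is at most $2\bar w(z_0)+5\sum_j\bar w(v_j)\le7\sum_j\bar w(v_j)$. The set $I_i$ stays independent, as no other egg labeled $i$ is adjacent to $D$.

\medskip\noindent\emph{Case 2: there is no such egg.}
Fewer than $s$ eggs are adjacent to $D$, so some label $i$ is absent among them. Expose the next layer of $Z_i$. We need it to contain a vertex $v\in A$. Choose $51$ neighbors of $v$ in $A$ independently at random. An egg adjacent to $D$ misses all of them with probability at most $t^{-1.02}$, so for some choice none does. These vertices and $v$ leave $U$ and form a new egg labeled $i$. Add $v$ to $I_i$.

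\medskip
Both cases preserve the requirements. Each use of a layer of $Z_i$ enlarges $I_i$, and $|I_i|<r$, so we never run out of layers. Each exposed layer needs to meet at most $t^2+1$ previously determined sets of size at least $t^{0.93}$. With the other copies fixed, the conditioning on $Z_i$ at most doubles the probability that one of its layers fails to do so. Hence with positive probability the process continues until $U=\emptyset$. Then $w(V(G))<104\sum_iw(I_i)+t^{0.99}\le104sa+t^{0.99}$, a contradiction.
\end{proof}

\begin{lem}\label{l:piece}
Let $\v(G)\le t^{1.001}$, $B\le t^{0.001}$, $s\le t$ and $0<a\le2$, and let $(W,\Psi)$ be a $B$-obstruction in $G$. Let $Q\subseteq W$ consist of vertices of weight at most $\eta$, and suppose that $G[Q]$ has no $K_s$ minor and $w(Q)\ge104sa+t^{0.995}$. Let $\mc I$ be a family of at most $t$ subsets of $W\setminus Q$, each of weight at most $2$. Then there is an independent set $J\subseteq Q$ with $w(J)\ge a$, $\Psi(J)\ge w(J)-o(1)$, and
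$$\Psi(I\cup J)\ge\Psi(I)+w(J)-\eta-o(1)\qquad\text{for all }I\in\mc I.$$
\end{lem}

\begin{proof}
Let $\xi=t^{-0.01}$, $r=3/\xi$ and $p=t^{-0.9}$. Delete from $Q$ the vertices of weight less than $\xi$, and let $Z$ be a $p$-random subset of the rest. For any set function $\Phi$ and any $J\subseteq Z$ with $|J|\le r$, the Cauchy--Schwarz inequality gives
$$\Big(\sum_{S\subseteq J,\,|S|\ge2}\Phi_S\Big)^2\le(1+1/r)^r\sum_{S\subseteq Z,\,|S|\ge2}r^{|S|}\Phi_S^2.$$
The right side does not depend on $J$. Its expectation is at most $3(rpB)^2\sigma^2$, where $\sigma^2=\sum_{|S|\ge2}B^{-|S|}\Phi_S^2$. For $\Phi=\Psi^I$ with $I\in\mc I$ we have $\sigma^2\le4B^2$. For $\Phi=\Psi$ we have $\sigma^2\le B^{-1}\sum_v\|\Psi^{\{v\}}\|_B^2\le B\,\v(G)$. By Markov's inequality, with high probability the right side is at most $\xi^2$ for all these functions.

By \eqref{e:bad}, $|E_\xi(I)\cap Q|\le t^{0.05}$ for each $I\in\mc I$. So with high probability $Z$ contains at most one vertex of each $E_\xi(I)$. By Lemma~\ref{l:RS}, we can choose $Z$ with both properties so that it contains an independent set $J$ of weight at least $a$. Taking $J$ minimal gives $w(J)\le3$ and $|J|\le r$. Then $\Psi(J)\ge w(J)-\xi$. For $I\in\mc I$ and $J'=J\setminus E_\xi(I)$,
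$$\Psi(I\cup J)\ge\Psi(J')+\Psi^I(J')\ge\Psi(I)+(1-\xi)w(J')-2\xi,$$
and $w(J')\ge w(J)-\eta$.
\end{proof}

Taking $a=2$, $\eta=1$ and $Q=W$, and recalling that $\Psi(J)\le1$, we obtain the following.

\begin{cor}\label{c:crude}
Let $\v(G)\le t^{1.001}$, $B\le t^{0.001}$ and $s\le t$. If $(W,\Psi)$ is a $B$-obstruction of weight at least $208s+t^{0.995}$, then $G[W]$ has a $K_s$ minor.
\end{cor}

\section{Proof of Theorem~\ref{t:linear}}\label{s:linear}

At linear connectivity, the reservoir can join only boundedly many components for each branch set. We therefore gather light vertices into connected pieces, using other vertices of much smaller total weight.

\begin{lem}\label{l:linear}
For all $0<\eps<1/100$ and $B\ge4$ there exists $C$ such that in a $Ct$-connected graph $G$ with no $K_t$ minor, every $B$-obstruction has weight at most $(1+6\eps)t$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:linsmall}, $\v(G)\le t^{1+o(1)}$. Suppose that $(W,\Psi)$ is a $B$-obstruction of larger weight. We may assume that $w(W)\le2t$. Set
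$$q=\Big\lceil\frac{10^5}{\eps^2}\Big\rceil,\quad\theta=\frac{\eps}{3q^2},\quad\lambda=\frac{\theta q}{1000},\quad\eta=\frac{\eps\lambda}8,\quad\delta=\frac\eps{18},\quad K=\Big\lceil\frac{4B^3}{\eps^3\eta^2}\Big\rceil,$$
and let $s=2\lceil t/q\rceil\le3t/q$. Taking an $\eps/4$-random set, we find a $k$-reservoir $R$ with $k=\gamma\eps^2Ct/16$, such that every vertex has at least $k$ neighbors in $R$ and $w(R\cap W)\le\eps t$. We take $C$ large enough for the applications of Corollary~\ref{c:knit} below.

Choose a maximal family of disjoint $K_s$ models in $W\setminus R$, each of total weight at most $3\theta t$. By Corollary~\ref{c:knit}(ii) it has fewer than $q^2$ members. Removing them from $W\setminus R$ leaves a set $U_0$ with $w(U_0)\ge(1+4\eps)t$, in which no set of weight at most $3\theta t$ contains a $K_s$ model. Therefore:

\begin{itemize}
\item[$(\dagger)$] Lemma~\ref{l:piece} applies, with $a=\lambda$, to every $Q\subseteq U_0$ with $\theta t/2\le w(Q)\le3\theta t$ whose vertices have weight at most $\eta$.
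\end{itemize}

\noindent\emph{Claim. Let $U\subseteq U_0$ consist of vertices of weight at most $\eta$, with $w(U)\ge\eps t$. Then there are a connected set $T\subseteq U$ and a set $Q\subseteq(U\cap N(T))\setminus T$ with $w(T)\le\eps\lambda/2$ and $\theta t/2\le w(Q)\le\theta t$.}

Suppose not. We partition $U$ into \emph{regions}, removing them one at a time. Let $U'$ be the part of $U$ that remains. Start with $T$ a single vertex of $U'$, and write $D=(T\cup N(T))\cap U'$. While $w(D)<\theta t$ and some $v\in D$ has neighbors in $U'\setminus D$ of total weight at least $\delta t\,w(v)$, add $v$ to $T$.

Apart from the first and the last, the vertices added have total weight at most $\theta/\delta$. Thus $w(T)\le2\eta+\theta/\delta\le\eps\lambda/2$. If $w(D)$ reached $\theta t$, the claim would hold. So we end with $w(D)<\theta t$, and $D$ is the next region. Every vertex $v$ then has neighbors of total weight less than $\delta t\,w(v)$ in later regions.

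Combine consecutive regions into at least $\eps/(3\theta)$ \emph{blocks}, each of weight between $\theta t$ and $2\theta t$. We go through the blocks in order and build an independent set $I$, initially empty. If the vertices of the block outside $N(I)$ have weight less than $\theta t/2$, skip the block. Otherwise use $(\dagger)$ to add to $I$ an independent set $J$ of these vertices, with $w(J)\ge\lambda$, increasing $\Psi(I)$ by at least $w(J)-2\eta\ge\frac23w(J)$.

At all times $w(I)\le\frac32\Psi(I)\le\frac32$. Hence at most $(\frac32\delta t)/(\theta t/2)=\eps/(6\theta)$ blocks are skipped. At the end
$$\Psi(I)\ge\frac{2\lambda}3\cdot\frac\eps{6\theta}=\frac{\eps q}{9000}>1,$$
a contradiction. This proves the claim.

\medskip
Now choose disjoint non-empty sets $X_1,\dots,X_m\subseteq U_0$ with maximal union, subject to the following conditions.
\begin{itemize}
\item Each $X_i$ contains an independent set $I_i$ with $\Psi(I_i)\ge(1-\eps)w(X_i)$.
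\item Every component of $G[X_i]$ has weight at least $\eta$.
\item Each $X_i$ is non-adjacent to at most $K$ of the earlier sets.
\end{itemize}
Then $w(X_i)\le1+2\eps$, and $X_i$ has at most $K$ components. By Corollary~\ref{c:knit}(i), $m<t$. So the unused vertices of $U_0$ have weight at least $2\eps t$.

Suppose that at least $\eps t$ unused vertices have weight more than $\eta$. By \eqref{e:bad}, each $E_\eps(I_i)$ contains at most $4B^3/(\eps\eta)^2$ of them. So one of them, say $v$, lies in at most $K$ of these sets. If there is an $i$ such that $v\notin E_\eps(I_i)$ and $v$ has no neighbor in $X_i$, add $v$ to $X_i$ and $I_i$. Otherwise append the set $\{v\}$. Either way we contradict maximality.

Hence the unused vertices of weight at most $\eta$ have total weight at least $\eps t$. Obtain $T$ and $Q$ from the claim, and then $J\subseteq Q$ from $(\dagger)$ with $\mc I=\{I_1,\dots,I_m\}$. The set $P=T\cup J$ is connected, $w(P)\ge\eta$, and $w(J)-2\eta\ge(1-\eps)w(P)$. If $P$ is non-adjacent to some $X_i$, add $P$ to $X_i$ and $J$ to $I_i$. Otherwise append $P$, with independent set $J$. This again contradicts maximality.
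\end{proof}

Lemma~\ref{l:linear} requires $B$ to be constant, so Theorem~\ref{t:round} leaves a constant fraction of the vertices uncolored. We finish by comparing several possible uncolored sets. The idea of building a minor from several such sets appears in~\cite{OAIb}; see the account in~\cite{PW26}.

\begin{proof}[Proof of Theorem~\ref{t:linear}]
It suffices to color $G$ from lists of size at least $(1+9\eps)t$, where $\eps<1/100$. Let $q=\lceil2000/\eps\rceil$, $B=40q^4$ and $B'=t^{0.001}$, and let $C$ be large. By Lemma~\ref{l:linsmall}, $\v(G)\le t^{1+o(1)}$. By the Chernoff bound we can divide the colors into three palettes so that each list has at least $\lceil(1+6\eps)t\rceil$ colors in the first and at least $\lceil\eps t\rceil$ in each of the others. Suppose that there is no coloring from the lists.

For $i=1,\dots,q^2$ we construct a set $U_i$ and a $B'$-obstruction $(W_i,\Psi_i)$ with $W_i\subseteq U_i$ and $w_i(W_i)>\eps t$. Extend its weight function $w_i$ by zero outside $W_i$, and write $\mu_i=w_i/w_i(W_i)$. At step $i$, apply Theorem~\ref{t:round} and Lemma~\ref{l:linear} with $\omega=\sum_{j<i}\mu_j$. They give a coloring from the first palette of all vertices outside a set $U_i$ with
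$$\sum_{j<i}\mu_j(U_i)\le4q^2/B=1/(10q^2).$$
If every $B'$-obstruction in $G[U_i]$ had weight at most $\eps t$, then Theorem~\ref{t:round} would color all but $4\v(G)/B'=o(t)$ vertices of $U_i$ from the second palette. The third palette would complete the coloring. So the required obstruction exists.

Taking a $1/(10q^2)$-random set, we find a $k$-reservoir $R$ with $k=\gamma Ct/(100q^4)$, such that every vertex has at least $k$ neighbors in $R$ and $\sum_j\mu_j(R)\le0.4$. The sets
$$W_j'=W_j\setminus\Big(R\cup\bigcup_{i>j}U_i\Big)$$
are disjoint, and $w_j(W'_j)\ge\eps t/2$. By Corollary~\ref{c:crude}, each contains a $K_{2\lceil t/q\rceil}$ model. Corollary~\ref{c:knit}(ii) now gives a $K_t$ minor, a contradiction.
\end{proof}

\section{Lower bounds}\label{s:lower}

The number of colors in our theorems is asymptotically optimal. Take the random graph with edge probability $1/2$ on $n=\lfloor t(\log t)^{1/3}\rfloor$ vertices. With high probability it is $n/5$-connected, and its largest complete minor has order $h=O(n/\sqrt{\log n})=o(t)$ by~\cite{BCE80}. Turning any $t-1-h$ vertices into a clique creates no $K_t$ minor, since at most $h$ branch sets of a model can avoid these vertices. The resulting graph needs $(1-o(1))t$ colors.

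Linear connectivity is necessary. For every $\eps>0$, Ryan's construction gives graphs $G$ with independence number two, with largest complete minor of arbitrarily large order $h$, and with $\chi(G)\ge(3/2-\eps)h$. Every graph with independence number two satisfies $4\chi(G)-\v(G)\le3h$; for both facts see~\cite[Section 1.1]{PW26}. It also satisfies $\v(G)+\omega(G)\le3h$, where $\omega(G)$ is the clique number~\cite{PST03}. Thus $\v(G)\ge(3-4\eps)h$ and $\omega(G)\le4\eps h$. Deleting a cutset leaves two cliques, so $G$ is $(3-12\eps)h$-connected.

\section{Further Improvements}\label{s:remarks}

We have not proved the exact bound at linear connectivity. The factor $\log\log t$ in Theorem~\ref{t:main} has two sources besides Lemma~\ref{l:small}, which Lemma~\ref{l:linsmall} partly replaces. The set $A$ in Lemma~\ref{l:exact} may have order $t\log\log t$ vertices. Also, to color all but $t/(\log t)^{O(1)}$ vertices we must allow obstructions with polylogarithmic $B$, and these leave each branch set with polylogarithmically many missing adjacencies to repair.

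\begin{que}
Is there a constant $C$ such that every $Ct$-connected graph with no $K_t$ minor is $(t-1)$-list-colorable? Does every $C>3$ work for large $t$?
\end{que}

\end{document}
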